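\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\tbeta}{\tilde{\beta}}

\begin{document}

\title{A sharp $(p,q)$-theorem for covers of growing homological complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider families of subcomplexes of a simplicial complex that excludes a complex $K$ as a homological minor. We assume that the intersection of any $m$ members has reduced Betti numbers less than $\Psi(m)$ in dimensions below $\dim K$. Goaoc, Holmsen and Pat\'akov\'a proved a $(p,q)$-theorem and a fractional Helly theorem for constant $\Psi$.

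We show that the threshold for the $(p,q)$-theorem is linear growth. If $\Psi(m)=o(m)$, the theorem holds for all $p\ge q>\mu(K)$, where $\mu(K)$ is the largest sum of dimensions of two disjoint faces of $K$. For $\Psi(m)=9m$ it fails for all $p$ and $q$, already in the plane. The fractional Helly theorem persists much further: it holds for $(\mu(K)+1)$-tuples whenever $\sum_m m^{-2}\log\Psi(m)$ converges. This proves the extension of the Kalai--Meshulam conjecture to forbidden homological minors proposed by Goaoc, Holmsen and Pat\'akov\'a.

The main tool is a colorful Helly theorem for sparse hypergraphs, with linear dependence on the Betti numbers. It is proved by random sampling and linear algebra.
\end{abstract}

\maketitle

\section{Introduction}

The fractional Helly theorem and the $(p,q)$-theorem of Alon and Kleitman~\cite{AK} were first proved for convex sets, but neither needs convexity. Both hold for good covers~\cite{AKMM}. Both also hold for set systems of bounded VC-dimension~\cite{Mat}, where the complexity of $m$ sets may grow polynomially with $m$. Kalai and Meshulam~\cite{Kalai} proposed a topological counterpart of the latter theory, in which complexity is measured by Betti numbers.

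\subsection{Problem statement}

Goaoc, Holmsen and Pat\'akov\'a~\cite{GHP} established both theorems in every space with a forbidden homological minor, provided that the Betti numbers of all intersections are bounded by a constant. They conjectured that, for the fractional Helly theorem, a polynomial bound suffices~\cite[Section~7]{GHP}. Bin~\cite{Bin} and Avvakumov, Bin and Goaoc~\cite{ABG} confirmed this for some unbounded functions that grow very slowly.

We ask how fast the Betti numbers may grow before each theorem breaks down. The answers for the two theorems turn out to be very different.

\subsection{Our setting}

We follow the conventions of~\cite{GHP}. Complexes are finite, and chains and homology have coefficients in $\ZZ_2$. We write $\beta_j$ and $\tbeta_j$ for the ordinary and the reduced Betti numbers.

\subsubsection*{Homological minors}
A chain map $C_\bullet(K)\to C_\bullet(X)$ is \emph{nontrivial} if it sends each vertex to a sum of an odd number of vertices. Following Wagner~\cite{Wagner}, we call $K$ a \emph{homological minor} of $X$, and write $K\prec_H X$, if some nontrivial chain map sends any two disjoint faces of $K$ to chains whose supports share no vertex. For example, the boundary $\partial\Delta_{d+1}$ of the $(d+1)$-simplex is not a homological minor of any complex in $\RR^d$. Likewise, the skeleton $\Delta_{2k+2}^{(k)}$ is not a homological minor of any complex in $\RR^{2k}$~\cite[Corollary~14 and Lemma~15]{GPPTW}.

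Throughout, $k=\dim K\geq 1$, the number of nonempty faces of $K$ is $|K|$, and
\[
\mu=\mu(K)=\max\{\dim\sigma+\dim\sigma' : \sigma,\sigma'\in K \text{ disjoint}\}.
\]
We assume that $K$ is not a single edge. (In that case $\mu=0$, and a family of isolated points violates both theorems.)

\subsubsection*{$(K,\Psi)$-free covers}
Let $\Psi\colon\NN\to\NN$ be nondecreasing. A \emph{$(K,\Psi)$-free cover} is a finite family $\FF$ of subcomplexes of a complex $X$ such that
\begin{enumerate}
\item[(i)] $K\not\prec_H X$, and
\item[(ii)] $\tbeta_j(\bigcap\GG)<\Psi(|\GG|)$ for all $0\le j<k$ and all nonempty $\GG\subseteq\FF$.
\end{enumerate}
The $(K,b)$-free covers of~\cite{GHP} correspond to $\Psi\equiv b$. We call $\Psi$ \emph{tame} if
\[
\sum_{m\ge1}\frac{\log\Psi(m)}{m^2}<\infty .
\]
Polynomials are tame, and so is any $\Psi$ with $\log\Psi(m)=O(m/\log^2 m)$.

A family has the \emph{$(p,q)$-property} if among any $p$ members some $q$ intersect. The \emph{$(p,q)$-theorem holds} for a class of families if the families of nonempty sets in the class that have this property can all be pierced by a bounded number of points. A family has \emph{Helly number at most $h$} if every subfamily with empty intersection contains at most $h$ members with empty intersection. We write $\pi_m(\FF)$ for the number of intersecting $m$-element subfamilies of $\FF$.

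\subsection{Main results}

Our first result locates the limit of the $(p,q)$-theorem.

\begin{theorem}[Sharp $(p,q)$-theorem]\label{t:pq}\
\begin{enumerate}
\item[(a)] If $\Psi(m)\le m/(5|K|^2)$ for all large $m$, then the $(p,q)$-theorem holds for $(K,\Psi)$-free covers for all $p\ge q>\mu(K)$.
\item[(b)] Let $k\ge1$, $K=\Delta^{(k)}_{2k+2}$ and $\Psi(m)=9^km$. For all $p$ and $T$ there is a $(K,\Psi)$-free cover in $\RR^{2k}$ in which every $p$ members intersect, and which cannot be pierced by $T$ points.
\end{enumerate}
\end{theorem}

The second result shows that the fractional Helly theorem survives far beyond this limit.

\begin{theorem}[Fractional Helly theorem]\label{t:fh}
For every $K$ there is $\gamma>0$, and for every tame $\Psi$ there is $c=c(K,\Psi)>0$, with the following property. If $\FF$ is a $(K,\Psi)$-free cover with $n>\mu$ members and $\pi_{\mu+1}(\FF)\ge\alpha\binom n{\mu+1}$, then at least $c\alpha^{\gamma}n$ members of $\FF$ have a common point.
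\end{theorem}

Between the two growth rates, large Helly numbers are the only obstruction to a $(p,q)$-theorem.

\begin{theorem}\label{t:hellypq}
For every tame $\Psi$, every $h$ and all $p\ge q>\mu(K)$, the $(p,q)$-theorem holds for the $(K,\Psi)$-free covers of Helly number at most $h$.
\end{theorem}

Three comments are in order.
\begin{itemize}
\item For polynomial $\Psi$, Theorem~\ref{t:fh} is the conjecture of~\cite{GHP} mentioned above.
\item The proofs of the positive results use only the chain complexes of the intersections. They apply verbatim to arbitrary subsets of a topological space, with singular chains and the singular version of homological minors~\cite{GPPTW,ABG}. With $K=\partial\Delta_{d+1}$, Theorem~\ref{t:fh} then gives the Kalai--Meshulam conjecture in $\RR^d$, as formulated in~\cite{GHP,ABG}.
\item For bounded VC-dimension, Matou\v sek~\cite{Mat} obtains both theorems from the same polynomial growth condition. Theorem~\ref{t:pq}(b) shows that this analogy fails for $(K,\Psi)$-free covers.
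\end{itemize}

Our main technical result needs some notation. Let $\Omega_1,\dots,\Omega_m$ be disjoint finite sets with union $\Omega$. A \emph{partial transversal} is a subset of $\Omega$ with at most one element in each part, and a \emph{transversal} has exactly one. An \emph{$m$-partite hypergraph} $\EE$ is a set of transversals, called its \emph{edges}. For $I\subseteq[m]$, we obtain $e-I$ from the edge $e$ by deleting its elements in the parts indexed by $I$. The sets $e-\{i\}$ are the \emph{ridges} of $\EE$. Given subcomplexes $F_v$ of $X$ for $v\in\Omega$, we put $X_\rho=\bigcap_{v\in\rho}F_v$.

\begin{theorem}[Sparse colorful Helly theorem]\label{t:sparse}
For every $K$ and $m>k$ there is $C=C(K,m)\ge1$ with the following property. Let $K\not\prec_H X$, let $b\ge1$, and let $\EE$ be an $m$-partite hypergraph with $R$ ridges. Suppose that for every edge $e$ we have $X_e\ne\emptyset$, and $\beta_j(X_\rho)\le b$ for all $j<k$ and all nonempty $\rho\subsetneq e$. If $|\EE|>CbR$, then there are disjoint edges $e,e'$ and sets $I,I'\subseteq[m]$ such that
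\[
|I|,|I'|\le k,\qquad |I|+|I'|\le\mu,\qquad X_{e-I}\cap X_{e'-I'}\neq\emptyset .
\]
In particular, some $2m-\mu$ of the sets $F_v$ intersect.
\end{theorem}

The weak colorful Helly theorem of~\cite{GHP} concerns the complete $m$-partite hypergraph, and its color classes have sizes given by iterated Ramsey-type bounds. Theorem~\ref{t:sparse} shows that size $O(b)$ suffices, and that completeness can be replaced by a large average degree. Inequalities of this kind were proved for planar sets by Kalai and Pat\'akov\'a~\cite{KP}.

\section{Proof outline}

\subsection{The sparse colorful Helly theorem}
We use the method of constrained chain maps~\cite{GPPTW} and the grid encoding of~\cite{GHP}. There, a subgrid on which all homological obstructions vanish is found by Ramsey theory. A sparse hypergraph need not contain any subgrid, so we allow each grid point to be a formal \emph{sum} of edges. Section~\ref{s:grid} shows that such a grid exists as soon as the edges outnumber the obstructions by a constant factor. This is in the spirit of Mader's theorem~\cite{Mader} on minors in graphs of large average degree, and of Wagner's work~\cite{Wagner} on its analogues for complexes. Section~\ref{s:sparse} turns the grid into a chain map from $K$.

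\subsection{The fractional Helly theorem}
Let $\alpha_m$ be the probability that $m$ random members intersect, repetitions allowed. Then $\alpha_m^{1/m}$ tends to the largest fraction of members through one point. We apply Theorem~\ref{t:sparse} with a fixed number of parts, each of whose elements is the intersection of $s$ random members. The Betti numbers then cost a factor polynomial in $\Psi$, but this cost is shared among $s$ sets. So doubling $m$ changes $\frac1m\log\alpha_m$ by roughly $\frac1m\log\Psi(m)$, and tameness makes these changes summable. This is carried out in Section~\ref{s:fh}.

\subsection{The $(p,q)$-theorem}
The method of Alon et al.~\cite{AKMM} needs a fractional Helly theorem for the family of all intersections, whose Betti numbers are not bounded here. If the Helly number is bounded, Theorem~\ref{t:fh} has a variant that yields a colorful Helly property. This property passes to intersections, and a theorem of Holmsen~\cite{Holmsen} converts it back into a fractional Helly theorem. Section~\ref{s:helly} shows that sublinear growth bounds the Helly number. Section~\ref{s:wrap} assembles these pieces and gives the counterexample.

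\section{Grids in sparse hypergraphs}\label{s:grid}

Let $\EE$ be an $m$-partite hypergraph. A \emph{chain} is an element of $\ZZ_2^{\EE}$, that is, a sum of edges.

A \emph{constraint} is a linear form $\lambda$ on chains, together with a partial transversal $\rho$ called its \emph{seat}. We require that $\rho$ misses at least one part and that $\lambda$ vanishes on every edge not containing $\rho$. The \emph{direction} $I(\lambda)\subseteq[m]$ is the nonempty set of indices of the parts missed by $\rho$. A \emph{constraint system} is a finite list $\Lambda$ of constraints that includes, for each ridge $\rho$, the form with seat $\rho$ that counts the edges containing $\rho$.

We identify $\ZZ_2^{[t]^m}$ with $(\ZZ_2^t)^{\otimes m}$, and points of $[t]^m$ with basis vectors. A vector is \emph{$I$-even} if it lies in the subspace obtained by replacing the factors indexed by $I$ with their subspaces of vectors of even weight.

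\begin{lemma}[Grid lemma]\label{l:grid}
For all $m\ge0$ and $t\ge1$ there is $C_0(m,t)$ such that the following holds. Let $\Lambda$ be a constraint system on $\EE$ with $|\EE|>C_0(m,t)|\Lambda|$. Then there are a coloring $\chi\colon\Omega\to[t]$ and a linear map $z\colon\ZZ_2^{[t]^m}\to\ZZ_2^{\EE}$ such that:
\begin{enumerate}
\item[(G1)] for $a\in[t]^m$, all vertices of all edges of $z(a)$ have colors in $\{a_1,\dots,a_m\}$;
\item[(G2)] for $a\in[t]^m$, the chain $z(a)$ has an odd number of edges;
\item[(G3)] $\lambda(z(\xi))=0$ for every $\lambda\in\Lambda$ and every $I(\lambda)$-even vector $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $m$. For $m=0$ there are no constraints, and $z$ sends the only grid point to the only edge. Let $m\ge1$ and put $C'=C_0(m-1,2t)$.

\subsubsection*{Pivots}
Put $\kappa=1/(2mt)$. Choose disjoint random sets $S_1,\dots,S_t\subseteq\Omega$ by placing each vertex, independently, in each $S_c$ with probability $\kappa$. Let $S$ be their union. Each edge avoids $S$ with probability at least $1/2$. Fix a linear order on $\EE$.

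Let $J\subseteq[m-1]$ and $c\in[t]$, and put $D=J\cup\{m\}$. Let $H_J$ be the linear map on chains whose coordinates are the constraints with direction contained in $D$. For an edge $e$, let $\EE_{J,c}(e)$ be the set of edges $f$ with $f-D=e-D$ and $f\setminus e\subseteq S_c$. Call $e$ a \emph{$(J,c)$-pivot} if $H_J(e)$ is not in the span of the vectors $H_J(f)$ with $f\in\EE_{J,c}(e)$ and $f<e$.

\begin{claim}
The expected number of $(J,c)$-pivots is at most $\kappa^{-m}|\Lambda|$.
\end{claim}

Call an edge \emph{selected} if its vertices in the parts indexed by $D$ all lie in $S_c$. Whether $e$ is a pivot depends only on the choices made for vertices outside $e$. This event is therefore independent of $e$ being selected, which has probability at least $\kappa^m$. So it suffices to show that the vectors $H_J(e)$ of the selected pivots are linearly independent. Two selected edges with $f-D=e-D$ satisfy $f\in\EE_{J,c}(e)$, so independence holds within each value of $e-D$. Different values use disjoint sets of coordinates, because the seat of a constraint with direction in $D$ determines $e-D$. This proves the claim.

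If $f\in\EE_{J,c}(e)$, then $\EE_{J,c}(f)\subseteq\EE_{J,c}(e)$. By induction along the order of $\EE$, we can thus choose for every edge $e$ a sum $P_{J,c}(e)$ of $(J,c)$-pivots from $\EE_{J,c}(e)$ with the same image under $H_J$ as $e$. Extending linearly, we have
\begin{equation}\label{e:P}
H_J\circ P_{J,c}=H_J .
\end{equation}

\subsubsection*{Passing to a link}
Let $\Pi$ be the set of triples $(J,c,f)$ such that $f$ is a $(J,c)$-pivot. Let $\EE'$ be the set of edges that avoid $S$ and are not pivots for any $(J,c)$. With $B=2^mt\kappa^{-m}$ we have
\[
\mathbb E|\Pi|\le B|\Lambda|\qquad\text{and}\qquad \mathbb E|\EE'|\ge\tfrac12|\EE|-B|\Lambda| .
\]
Taking $C_0(m,t)=2\big(B+C'(1+B)\big)$, we can therefore fix an outcome with $|\EE'|>C'(|\Lambda|+|\Pi|)$. By averaging, some $v\in\Omega_m$ satisfies
\[
|\EE'_v|>C'(|\Lambda_v|+|\Pi_v|).
\]
Here $\EE'_v$ consists of the edges of $\EE'$ through $v$, the list $\Lambda_v$ of the constraints whose seat contains $v$, and $\Pi_v$ of the triples with $v\in f$. Note that $v\notin S$.

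Regard $\EE'_v$ as an $(m-1)$-partite hypergraph. We equip it with the constraints in $\Lambda_v$, which include those of its ridges, and with some new ones. For $(J,c,f)\in\Pi_v$, consider the form sending $e\in\EE'_v$ to the coefficient of $f$ in $P_{J,c}(e)$, and discard it if it is zero. If this coefficient is nonzero, then $f\cap e=f\setminus S$ because $e$ avoids $S$, and $f\ne e$ because $e$ is not a pivot. So the form is a constraint with seat $f\setminus(S\cup\{v\})$, and its direction is a nonempty subset of $J$.

The induction hypothesis provides a coloring $\chi'$ with $2t$ colors and a linear map $y$ on $\ZZ_2^{[2t]^{m-1}}$. We view its values as chains of edges through $v$. By (G3) for the new constraints,
\begin{equation}\label{e:avoid}
\text{if $\xi$ is $J$-even, then no edge of $P_{J,c}(y(\xi))$ contains $v$.}
\end{equation}

\subsubsection*{The grid}
Write $[x]$ for the basis vector of $\ZZ_2^{2t}$ indexed by $x$. For $a\in[t]^{m-1}$, let $\xi_{J,c}(a)$ be the tensor product whose $i$th factor is $[a_i]+[t+c]$ for $i\in J$ and $[t+c]$ for $i\notin J$. Extend $\xi_{J,c}$ linearly to $\ZZ_2^{[t]^{m-1}}$. For every $\eta$ in this space, $\xi_{J,c}(\eta)$ is $J$-even and
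\begin{equation}\label{e:newton}
\sum_{J\subseteq[m-1]}\xi_{J,c}(\eta)=\eta,\qquad
\xi_{J,c}(\eta)=0\ \text{ if $\eta$ is $I$-even and $I\not\subseteq J$.}
\end{equation}
Define
\[
z(\eta\otimes[c])=\sum_{J\subseteq[m-1]}P_{J,c}\big(y(\xi_{J,c}(\eta))\big).
\]
Give the vertices of $S_c$ color $c$. Color the other vertices of $\Omega_1\cup\dots\cup\Omega_{m-1}$ by $\chi'$ reduced modulo $t$, and the remaining vertices arbitrarily.

By~\eqref{e:avoid}, every vertex appearing in $z(a,c)$ either lies in $S_c$, or is a vertex other than $v$ that appears in some $y(a')$ with $a'_i\in\{a_i,t+c\}$ for all $i$. This gives (G1).

The parity of a chain is the sum of the ridge constraints of direction $\{m\}$. By~\eqref{e:P}, each $P_{J,c}$ therefore preserves parity. By~\eqref{e:newton}, $z(a,c)$ has the same parity as $y(a)$, which gives (G2).

For (G3), let $\lambda\in\Lambda$, put $I=I(\lambda)\setminus\{m\}$, and let $\eta$ be $I$-even. Only the sets $J\supseteq I$ contribute to $z(\eta\otimes[c])$, and for these $\lambda$ is a coordinate of $H_J$. So~\eqref{e:P} and~\eqref{e:newton} give
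\[
\lambda\big(z(\eta\otimes[c])\big)=\lambda(y(\eta)).
\]
If $m\in I(\lambda)$, it suffices to note that the right-hand side does not depend on $c$. If $m\notin I(\lambda)$, the right-hand side is zero. This follows from the induction hypothesis when $\lambda\in\Lambda_v$, and otherwise $\lambda$ vanishes on all edges through $v$.
\end{proof}

\section{From grids to homological minors}\label{s:sparse}

\begin{proof}[Proof of Theorem~\ref{t:sparse}]
Let $[t]$ be the vertex set of $K$.

\subsubsection*{The constraints}
For $|I|\le k$ we define linear maps $g_I\colon\ZZ_2^{\EE}\to C_{|I|}(X)$ with $g_I(e)\in C_{|I|}(X_{e-I})$ for every edge $e$. Let $g_\emptyset(e)$ be a vertex of $X_e$. For $1\le|I|\le k$, put
\[
u_I=\sum_{i\in I}g_{I\setminus\{i\}},
\]
so that $u_I(e)\in C_{|I|-1}(X_{e-I})$. For every $\rho$ of the form $e-I$, choose linear maps
\[
\operatorname{cl}_\rho\colon C_{|I|-1}(X_\rho)\to H_{|I|-1}(X_\rho),\qquad
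s_\rho\colon C_{|I|-1}(X_\rho)\to C_{|I|}(X_\rho),
\]
such that $\operatorname{cl}_\rho$ sends each cycle to its class and $\partial s_\rho$ is the identity on boundaries. Set $g_I(e)=s_{e-I}(u_I(e))$.

For a chain $\zeta$, let $\zeta_\rho$ be the sum of its edges that contain $\rho$. The coordinates of $\zeta\mapsto\operatorname{cl}_\rho(u_I(\zeta_\rho))$ are at most $b$ constraints with seat $\rho$. Let $\Lambda$ consist of all these constraints and the ridge constraints. Every seat is a subset of a ridge, so $|\Lambda|\le2^{m+1}bR$. Call $\zeta$ \emph{$I$-closed} if all constraints with direction contained in $I$ vanish on it.

\begin{claim}\label{c:boundary}
If $1\le|I|\le k$ and $\zeta$ is $I$-closed, then $\partial g_I(\zeta)=u_I(\zeta)$.
\end{claim}

A constraint with direction in $I$ is supported on edges with a single value of $e-I$. Hence $\zeta_\rho$ is $I$-closed for each such value $\rho$, and we may assume $\zeta=\zeta_\rho$. The chain $u_I(\zeta)$ is a cycle. This is clear for $|I|=1$. For larger $I$, induction gives
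\[
\partial u_I(\zeta)=\sum_{i\in I}\ \sum_{j\in I\setminus\{i\}}g_{I\setminus\{i,j\}}(\zeta)=0 .
\]
The class of this cycle in $X_\rho$ vanishes by the constraints with seat $\rho$. So it is a boundary, and the claim follows.

\subsubsection*{The chain map}
Take $C=\max\{1,2^{m+1}C_0(m,t)\}$, and let $\chi$ and $z$ be given by Lemma~\ref{l:grid}. For nonempty $\sigma\subseteq[t]$, consider the two-term chain complex given by the inclusion of the vectors of even weight (degree $1$) into $\ZZ_2^\sigma$ (degree $0$). Let $Q(\sigma)$ be its $m$th tensor power. In degree $j$, it is the direct sum over $|I|=j$ of the spaces of $I$-even vectors in $\ZZ_2^{\sigma^m}$. Its differential is
\[
\partial(I,\xi)=\sum_{i\in I}(I\setminus\{i\},\xi).
\]
By the K\"unneth formula, its only homology is one copy of $\ZZ_2$ in degree $0$, detected by parity. By induction on dimension, there is therefore a chain map $\theta\colon C_\bullet(K)\to Q([t])$ that sends each vertex $i$ to $(\emptyset,(i,\dots,i))$ and each face $\sigma$ into $Q(\sigma)$.

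If $\xi$ is $I$-even, then $z(\xi)$ is $I$-closed by (G3). By Claim~\ref{c:boundary}, the assignment $(I,\xi)\mapsto g_I(z(\xi))$ is a chain map in degrees up to $k$. Composing it with $\theta$ gives a chain map $\varphi\colon C_\bullet(K)\to C_\bullet(X)$, which is nontrivial by (G2). By (G1), each simplex of $\varphi(\sigma)$ lies in some $X_{e-I}$ with $|I|=\dim\sigma$ and $\chi(e)\subseteq\sigma$.

Since $K\not\prec_H X$, the images of two disjoint faces $\sigma$ and $\sigma'$ share a vertex. This vertex lies in some $X_{e-I}\cap X_{e'-I'}$ with $|I|=\dim\sigma$ and $|I'|=\dim\sigma'$. The edges $e$ and $e'$ are disjoint because they use disjoint sets of colors.
\end{proof}

\section{The fractional Helly theorem}\label{s:fh}

Let $\FF$ be a $(K,\Psi)$-free cover and $\nu$ a probability distribution on its members. Let $\omega$ be the largest weight of an intersecting subfamily, and assume $\omega>0$. Let $\alpha_m$ be the probability that $m$ independent samples from $\nu$ intersect, with $\alpha_0=1$. Put
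\[
y(m)=-\log\alpha_m,\qquad r(m)=y(m)/m,\qquad r_\infty=-\log\omega .
\]
Since $\alpha_{m+m'}\le\alpha_m\alpha_{m'}$, the function $y$ is superadditive and nondecreasing. Since $\omega^m\le\alpha_m\le2^{|\FF|}\omega^m$, we have $0\le r(m)\le r_\infty$ and $r(m)\to r_\infty$.

\subsection{A crossing inequality}
We amplify Theorem~\ref{t:sparse} by sampling and deletion, as in the standard proof of the crossing lemma and in~\cite{CS}.

\begin{lemma}\label{l:crossing}
Let $L>k$ and $s\ge1$, and put $x_j=y(js)$. There are $0\le i,i'\le k$ with $i+i'\le\mu$ such that
\begin{equation}\label{e:crossing}
x_{2L-i-i'}+x_i\le x_L+(L-i')(x_L-x_{L-1})+L\log\Psi(Ls)+C_L,
\end{equation}
where $C_L\ge0$ depends only on $K$ and $L$.
\end{lemma}

\begin{proof}
Put $A_j=\alpha_{js}$, $b=\Psi(Ls)$ and $C=C(K,L)$. Take $L$ parts of size $n=\lceil 2CbLA_{L-1}/A_L\rceil$, so that $n\le3CbLA_{L-1}/A_L$. For each vertex $v$, independently, let $F_v$ be the intersection of $s$ samples from $\nu$. Any $j$ given vertices then have intersecting sets with probability $A_j$.

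Let $\EE$ consist of the transversals $e$ with $X_e\neq\emptyset$. Call a pair $(i,i')$ \emph{admissible} if $0\le i,i'\le k$ and $i+i'\le\mu$. Call $e\in\EE$ \emph{crossed} if $X_{e-I}\cap X_{\rho}\ne\emptyset$ for some $I$ and some partial transversal $\rho$ disjoint from $e$, with $(|I|,L-|\rho|)$ admissible. By Theorem~\ref{t:sparse}, the number of uncrossed edges is at most $Cb$ times the number of ridges of $\EE$. Its expectation is therefore at most
\[
CbLn^{L-1}A_{L-1}\le\tfrac12n^LA_L=\tfrac12\,\mathbb E|\EE| .
\]

Fix a transversal $e$, together with $I$ and $\rho$, and put $i=|I|$ and $i'=L-|\rho|$. If $e$ is a crossed edge with these witnesses, then the sets indexed by $e\setminus(e-I)$ intersect, and so do those indexed by $(e-I)\cup\rho$. These two events are independent and have probabilities $A_i$ and $A_{2L-i-i'}$. There are at most $4^L$ choices for $I$ and the parts missed by $\rho$. Hence some admissible pair satisfies
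\[
\tfrac12n^LA_L\le4^L\,n^L\,n^{L-i'}A_iA_{2L-i-i'} .
\]
Taking logarithms gives~\eqref{e:crossing}.
\end{proof}

\subsection{Summing over scales}

\begin{proposition}\label{p:scales}
There are an integer $N>k$ and a constant $C_1$, both depending only on $K$, such that every positive multiple $m$ of $2N$ satisfies
\[
\log\frac1\omega\le\frac8m\log\frac1{\alpha_m}+C_1\sum_{u\ge m}\frac{1+\log\Psi(u)}{u^2}.
\]
\end{proposition}

\begin{proof}
Choose a power of two $N>k$ such that $\ell=\log_2(4N)$ satisfies $4k\ell/N\le1/8$.

Fix $s$, put $x_j=y(js)$, and put $\tilde x_j=x_j-jx_1$. By superadditivity, the sequence $\tilde x_j$ is nonnegative and nondecreasing. Replacing $x$ by $\tilde x$ subtracts $(2L-i')x_1$ from both sides of~\eqref{e:crossing}. So for $N<L\le2N$,
\[
\tilde x_{2L-2k}\le\tilde x_L+L(\tilde x_L-\tilde x_{L-1})+E(s),
\]
where $E(s)=2N\log\Psi(2Ns)+\max_{N<L\le2N}C_L$. We rewrite this as
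\[
\tilde x_{2L}-2\tilde x_L\le L(L-1)\Big(\frac{\tilde x_L}{L}-\frac{\tilde x_{L-1}}{L-1}\Big)+(\tilde x_{2L}-\tilde x_{2L-2k})+E(s).
\]
Divide by $sL(L-1)$ and sum over $N<L\le2N$. We use the identity $\tilde x_j=js\,(r(js)-r(s))$, together with
\[
\sum_L\frac1{L(L-1)}=\frac1{2N},\qquad L(L-1)\ge N^2,\qquad\sum_L(\tilde x_{2L}-\tilde x_{2L-2k})\le k\,\tilde x_{4N}.
\]
With $R(s)=\sum_{N<L\le2N}r(Ls)/(L-1)$, the result is
\[
2\big(R(2s)-R(s)\big)\le r(2Ns)-r(Ns)+\frac{4k}N\big(r(4Ns)-r(s)\big)+\frac{E(s)}{2Ns}.
\]

Now write $m=2Ns_0$ and sum this inequality over $s=s_0,2s_0,4s_0,\dots$. All terms but the last telescope, and the differences $r(4Ns)-r(s)$ add up to at most $\ell r_\infty$. Moreover,
\[
\lim_{s\to\infty}R(s)=r_\infty\sum_{j=N}^{2N-1}\frac1j\ge r_\infty\log2,\qquad
R(s_0)\le\frac{y(m)}{s_0}\sum_L\frac1{L(L-1)}=r(m).
\]
Hence
\[
\Big(2\log2-1-\frac18\Big)r_\infty\le2r(m)+\sum_{j\ge0}\frac{E(2^js_0)}{2^jm}.
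\]
The coefficient on the left exceeds $1/4$. Finally, since $\Psi$ is nondecreasing, we have $(1+\log\Psi(w))/w\le2\sum_{w\le u<2w}(1+\log\Psi(u))/u^2$ for every $w$. Applying this with $w=2^jm$ finishes the proof.
\end{proof}

\begin{corollary}\label{c:weighted}
If $\Psi$ is tame, then $\omega\ge c\,\alpha_{\mu+1}^{\gamma}$, where $\gamma=\gamma(K)>0$ and $c=c(K,\Psi)>0$.
\end{corollary}

\begin{proof}
Suppose first that $K$ is not a simplex, so that $\mu\ge k$. For $m>\mu$, apply Lemma~\ref{l:crossing} with $L=m$ and $s=1$. Since $2m-\mu\ge m+1$, we get
\[
y(m+1)\le(m+1)y(m)+m\log\Psi(m)+C_m .
\]
Apply this for $m=\mu+1,\dots,2N-1$, and then use Proposition~\ref{p:scales} with $m=2N$.

Now let $K=\Delta_k$ with $k\ge2$. The triangle $\Delta_2$ is a homological minor of the star $K_{1,3}$: send its vertices to the leaves, its edges to the paths between them, and its $2$-face to zero. Joining with the identity of $\Delta_{k-3}$, which is empty for $k=2$, shows that $K\prec_HK'$ for $K'=K_{1,3}*\Delta_{k-3}$. The relation $\prec_H$ is transitive and $\dim K'=k-1$, so $\FF$ is a $(K',\Psi)$-free cover. Since $\mu(K')=k-1=\mu(K)$ and $K'$ is not a simplex, the first case applies.
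\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fh}]
Let $\nu$ be uniform and $q=\mu+1$. Then $\alpha_q\ge\alpha\binom nq q!/n^q\ge\alpha\,q!/q^q$, and Corollary~\ref{c:weighted} applies.
\end{proof}

\section{Helly numbers}\label{s:helly}

Helly numbers of $(K,b)$-free covers were first bounded in~\cite{GPPTW}, using Ramsey's theorem. We need a bound that is linear in $b$. We obtain it from a leave-one-out argument like the sampling lemma of~\cite{GW}, based on the following fact:
\begin{equation}\label{e:loo}
\parbox{0.84\textwidth}{in any list of subspaces of a vector space of dimension at most $b$, all but at most $b$ are contained in the sum of the others.}
\end{equation}
Indeed, choosing in each exceptional subspace a vector outside the sum of the others gives a linearly independent set.

\begin{lemma}\label{l:helly}
Let $F_1,\dots,F_n$ be an inclusion-minimal subfamily with empty intersection of a $(K,\Psi)$-free cover. Then $n\le4|K|^2\Psi(n)+1$.
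\end{lemma}

\begin{proof}
Put $b=\Psi(n)$ and $a=2|K|b$, and suppose that $n>2|K|a+1$. For $U\subsetneq[n]$, let $Y_U=\bigcap_{i\notin U}F_i$. These complexes increase with $U$ and satisfy $\beta_j(Y_U)\le b$ for $j<k$. Moreover, $Y_U\cap Y_{U'}=\emptyset$ whenever $U\cap U'=\emptyset$.

Choose uniformly at random an element $u\in[n]$ and $a$-element sets $R_\sigma,R'_\sigma\subseteq[n]\setminus\{u\}$ for all nonempty $\sigma\in K$, all of these sets being pairwise disjoint. Put
\[
P_\sigma=\bigcup_{\rho\subsetneq\sigma}(R_\rho\cup R'_\rho),\qquad P'_\sigma=P_\sigma\cup R_\sigma,\qquad S_\sigma=P'_\sigma\cup R'_\sigma .
\]
Writing $U+u$ for $U\cup\{u\}$, consider two events for each face $\sigma$, where $j=\dim\sigma$.
\begin{enumerate}
\item[(A)] For $j\ge1$: every $(j-1)$-cycle of $Y_{P_\sigma}$ that bounds in $Y_{P_\sigma+u}$ also bounds in $Y_{P'_\sigma}$.
\item[(B)] For $j<k$: every $j$-cycle of $Y_{P'_\sigma+u}$ is homologous in $Y_{S_\sigma+u}$ to a cycle of $Y_{S_\sigma}$.
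\end{enumerate}
For (A), condition on $P_\sigma$ and on $W=R_\sigma+u$, so that $u$ is uniform in $W$. Apply~\eqref{e:loo} to the kernels of $H_{j-1}(Y_{P_\sigma})\to H_{j-1}(Y_{P_\sigma+w})$ for $w\in W$. For (B), condition on $P'_\sigma$ and on $W=R'_\sigma+u$. Apply~\eqref{e:loo} to the images of $H_j(Y_{P'_\sigma+w})\to H_j(Y_{P'_\sigma\cup W})$ for $w\in W$. In both cases the event fails with probability at most $b/(a+1)$. Since $2|K|b<a+1$, we can fix an outcome in which all the events hold.

By minimality, $Y_{\{u\}}$ has a vertex $x$. Let $\varepsilon$ be the chain map that sends the vertices of $K$ to $x$ and all other faces to $0$. By induction on $j=\dim\sigma$, we construct $\varphi(\sigma)\in C_j(Y_{S_\sigma})$ and, for $j<k$, also $D(\sigma)\in C_{j+1}(Y_{S_\sigma+u})$, such that
\[
\partial\varphi(\sigma)=\varphi(\partial\sigma),\qquad\partial D(\sigma)=\varphi(\sigma)+\varepsilon(\sigma)+D(\partial\sigma).
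\]
For $j=0$, apply (B) to the cycle $x$. The resulting chain $\varphi(\sigma)$ has an odd number of vertices. For $j\ge1$, the cycle $\varphi(\partial\sigma)$ lies in $Y_{P_\sigma}$ and equals $\partial D(\partial\sigma)$. By (A), it bounds a chain $\psi$ in $Y_{P'_\sigma}$. If $j=k$, put $\varphi(\sigma)=\psi$. If $j<k$, apply (B) to the cycle $\psi+D(\partial\sigma)$. This gives a cycle $\zeta$ in $Y_{S_\sigma}$ and a chain $D(\sigma)$ with $\partial D(\sigma)=\psi+D(\partial\sigma)+\zeta$, and we put $\varphi(\sigma)=\psi+\zeta$.

Disjoint faces have disjoint sets $S_\sigma$. So $\varphi$ shows that $K\prec_HX$, a contradiction.
\end{proof}

\section{Wrapping up}\label{s:wrap}

\subsection{The $(p,q)$-theorem}
We first derive a colorful Helly property for small color classes.

\begin{lemma}\label{l:colorful}
For every $K$, every tame $\Psi$ and every $h\ge2$ there is $M\ge h$ with the following property. Let $\FF_1,\dots,\FF_M$ be nonempty subfamilies of a $(K,\Psi)$-free cover, each of size at most $h$. If every choice of one member from each $\FF_i$ intersects, then some $\FF_i$ has nonempty intersection.
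\end{lemma}

\begin{proof}
By tameness and Proposition~\ref{p:scales}, there is $m=m(K,\Psi,h)$ such that $\alpha_m\ge1/2$ implies $\omega>1-1/h$. Take $M=\max\{h,m^2\}$. Let $\nu$ choose a uniform index $i$ and then a uniform member of $\FF_i$. With probability at least $1/2$, the $m$ samples have distinct indices, and then they intersect. So $\omega>1-1/h$. If every $\FF_i$ had empty intersection, each point would miss a member of each $\FF_i$, giving $\omega\le1-1/h$.
\end{proof}

We use two known results. For a finite family $\GG$ of nonempty sets, let $\tau(\GG)$ be its piercing number and $\tau^*(\GG)$ its fractional piercing number. Let $\GG^\cap$ be the family of intersections of its nonempty subfamilies.

\begin{theorem*}[{Holmsen~\cite[Theorem~1.2]{Holmsen}}]
For $M\ge h\ge2$ and $\alpha\in(0,1)$ there is $\delta>0$ such that the following holds. Let $H$ be an $h$-uniform hypergraph on $n$ vertices with at least $\alpha\binom nM$ cliques of size $M$. Suppose that $H$ does not have $M$ pairwise disjoint non-edges such that every choice of one vertex from each is a clique. Then $H$ has a clique of size at least $\delta n$.
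\end{theorem*}

\begin{theorem*}[{Alon, Kalai, Matou\v sek and Meshulam~\cite[Theorem~9]{AKMM}}]
For every $M\ge2$ there is $\alpha>0$ such that the following holds for all $\delta>0$. Suppose that whenever $G_1,\dots,G_n\in\GG^\cap$ (repetitions allowed) have at least $\alpha\binom nM$ intersecting $M$-tuples, some $\lfloor\delta n\rfloor$ of them intersect. Then $\tau(\GG)\le c_1\tau^*(\GG)^{c_2}$, where $c_1$ and $c_2$ depend only on $M$ and $\delta$.
\end{theorem*}

\begin{proof}[Proof of Theorem~\ref{t:hellypq}]
We may assume $h\ge2$. Let $M$ be given by Lemma~\ref{l:colorful}. If some members of $\FF^\cap$ have empty intersection, then there are at most $h$ members of $\FF$ with empty intersection, each containing one of them. This has two consequences.

First, $\FF^\cap$ has Helly number at most $h$. Second, $\FF^\cap$ does not contain $M$ non-intersecting $h$-tuples such that every choice of one set from each tuple intersects. Indeed, replacing each tuple by members of $\FF$ as above would contradict Lemma~\ref{l:colorful}.

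Given $G_1,\dots,G_n\in\FF^\cap$, we can therefore apply Holmsen's theorem to the hypergraph of intersecting $h$-tuples of indices. Its cliques of size at least $h$ are exactly the intersecting subfamilies of that size. So $\FF^\cap$ satisfies the hypothesis of the theorem of Alon et al., with some $\delta<1/M$ depending only on $K$, $\Psi$ and $h$. Hence
\begin{equation}\label{e:nets}
\tau(\GG)\le c_1\tau^*(\GG)^{c_2}\quad\text{for every family $\GG\subseteq\FF^\cap$ of nonempty sets,}
\end{equation}
where $c_1$ and $c_2$ depend only on $K$, $\Psi$ and $h$.

It remains to bound $\tau^*(\FF)$ when $\FF$ has the $(p,q)$-property. By linear programming duality, there is a distribution $\nu$ on $\FF$ with $\omega=1/\tau^*(\FF)$. Among any $pq$ samples, either $p$ are distinct or $q$ are equal, and in both cases some $q$ of them intersect. Thus $\alpha_{\mu+1}\ge\alpha_q\ge1/\binom{pq}q$, and Corollary~\ref{c:weighted} bounds $\tau^*(\FF)$.
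\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pq}(a)]
The function $\Psi$ is tame. For all large $n$ we have $4|K|^2\Psi(n)+1\le\frac45n+1<n$, so Lemma~\ref{l:helly} bounds the Helly number in terms of $K$ and $\Psi$. Now apply Theorem~\ref{t:hellypq}.
\end{proof}

\subsection{Failure at linear growth}
Alon et al.~\cite{AKMM} already observed, for abstract set systems, that the hypotheses of their theorem cannot simply be dropped. We give a geometric example in which each set is a cube with $T$ small holes. The holes are placed at different scales, so that two sets interact nontrivially at only one scale. Theorem~\ref{t:pq}(b) is the case $d=2k$ of the following statement, since $k-1\le2k-2$.

\begin{proposition}\label{p:example}
For all $d\ge2$, $p$ and $T$ there is a finite family of subcomplexes of a triangulation of $[0,1]^d$ such that:
\begin{enumerate}
\item[(i)] every $p$ members intersect;
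\item[(ii)] no $T$ points pierce the family;
\item[(iii)] the intersection of any $m\geq 1$ members has $\tbeta_j\le3^d(m-1)$ for all $0\le j\le d-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\ell_0$ with $2^{\ell_0}>2p$. We build a rooted tree of depth $T$, one level at a time. Each node $w$ of depth less than $T$ receives an integer $\ell(w)\ge\ell_0$ not used for any other node. It has one child for each closed cube of the grid subdivision of $[0,1]^d$ with side $2^{-\ell(w)}$. A leaf thus determines a sequence of cubes $Q_1,\dots,Q_T$.

View $\RR^d$ inside the sphere $S^d$, and let $O$ be the closed ball $S^d\setminus(0,1)^d$. To each leaf we associate the closed set $A=O\cup Q_1\cup\dots\cup Q_T$. Triangulate $S^d$ so that $O$ and all the cubes are subcomplexes, and pass to the barycentric subdivision. The member of our family for this leaf is the subcomplex induced on the vertices outside $A$. It lies in $[0,1]^d$ and is disjoint from $A$. The intersection of several members is a deformation retract of the complement of the union of their sets $A$.

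The cubes of one leaf have distinct sizes, so their total volume is at most $2^{1-\ell_0}<1/p$. This gives (i). For (ii), given points $x_1,\dots,x_T\in[0,1]^d$, descend the tree choosing $Q_i\ni x_i$. The resulting member contains none of the points.

For (iii), take $m$ leaves and let $Z$ be the union of their sets $A$. Consider the subtree formed by their paths from the root, and let $g_w$ be the number of children of an inner node $w$ in this subtree. Then $\sum_w(g_w-1)=m-1$. Build $Z$ from $O$ by adding the cubes of the subtree in order of decreasing size, so that the children of each node are consecutive. When a cube $Q$ is added to the current union $Z'$, the Mayer--Vietoris sequence gives
\[
\beta_i(Z'\cup Q)\le\beta_i(Z')+\tbeta_{i-1}(Z'\cap Q)\qquad\text{for }i\ge1,
\]
where the last term is $0$ if the intersection is empty. The set $Z'\cap Q$ is a union of faces of $Q$, so this term is at most $3^d$.

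Suppose that $Q$ is the first child of its parent to be added. Then all earlier cubes are strictly larger, so $Z'\cap\RR^d$ is a union of cubes of the grid of $\RR^d$ with twice the side of $Q$. Let $Q^+$ be the cube of that grid containing $Q$, and let $v$ be the common corner of $Q$ and $Q^+$. The set $Z'\cap Q^+$ is a union of faces of $Q^+$. Each of these that meets $Q$ does so in a face of $Q$ containing $v$. So $Z'\cap Q$ is empty or star-shaped, and the term vanishes.

Only $m-1$ cubes are not first children. Hence $\beta_i(Z)\le3^d(m-1)$ for all $i\ge1$. Alexander duality gives (iii).
\end{proof}

\section{Discussion and outlook}

\subsubsection*{Radon numbers}
The \emph{hull} of a set of points is the intersection of all members of $\FF$ containing it, or $X$ if there are none. The \emph{Radon number} is the least $n$ such that any $n$ points can be split into two parts with intersecting hulls. It is bounded for constant $\Psi$~\cite{Pat} and for some very slowly growing $\Psi$~\cite{ABG}. An argument of Moran and Yehudayoff~\cite{MY} gives the following extension.

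\begin{corollary}
Under the hypotheses of Theorem~\ref{t:pq}(a), the Radon number is bounded in terms of $K$ and $\Psi$. Under those of Theorem~\ref{t:hellypq}, it is bounded in terms of $K$, $\Psi$ and $h$.
\end{corollary}

\begin{proof}
Suppose that $4a$ points admit no such split, and let $\GG$ consist of the hulls of their $a$-element subsets. Disjoint subsets have disjoint hulls, so $\GG\subseteq\FF^\cap$. Giving weight $1/a$ to each point shows that $\tau^*(\GG)\le4$. A piercing set of $\GG$ yields a proper coloring of the Kneser graph, so $\tau(\GG)\ge2a+2$ by Lov\'asz's theorem~\cite{Lovasz}. Now~\eqref{e:nets} bounds $a$.
\end{proof}

Thus, for tame $\Psi$, a bound on the Helly number implies a bound on the Radon number. The converse holds for all set systems.

\subsubsection*{Upper bound theorems}
Let $m>k$, and suppose that no $2m-\mu$ members of a $(K,b)$-free cover $\FF$ intersect. Applying Theorem~\ref{t:sparse} to a random partition of $\FF$ into $m$ parts gives
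\[
\pi_m(\FF)\le C(K,m)\,\frac{m^m}{m!}\;b\,\pi_{m-1}(\FF).
\]
This extends the planar inequalities of~\cite{KP}, up to the constants, and is a partial answer to the question in~\cite{GHP} about upper bound theorems. We have not tried to optimize the exponent $\gamma$ in Theorem~\ref{t:fh}.

\begin{question}
Can one take $\gamma=1$ for every $K$, as for convex sets?
\end{question}

\subsubsection*{Leray numbers}
Goaoc, Holmsen and Pat\'akov\'a also conjecture that nerves of $(K,b)$-free covers have bounded Leray number. Our arguments do not settle this. Since a bounded Leray number implies a $(p,q)$-theorem~\cite{AKMM}, Proposition~\ref{p:example} shows that the conjecture cannot extend to all linear functions $\Psi$.

\begin{thebibliography}{99}

\bibitem{AKMM} N. Alon, G. Kalai, J. Matou\v sek and R. Meshulam, Transversal numbers for hypergraphs arising in geometry, \emph{Adv. in Appl. Math.} 29 (2002), 79--101.

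\bibitem{AK} N. Alon and D. J. Kleitman, Piercing convex sets and the Hadwiger--Debrunner $(p,q)$-problem, \emph{Adv. Math.} 96 (1992), 103--112.

\bibitem{ABG} S. Avvakumov, M. Bin and X. Goaoc, Intersection patterns of set systems on manifolds with slowly growing homological shatter functions, \emph{Proc. SoCG 2026}; arXiv:2601.02920.

\bibitem{Bin} M. Bin, A fractional Helly theorem for set systems with slowly growing homological shatter function, arXiv:2411.18605.

\bibitem{CS} K. L. Clarkson and P. W. Shor, Applications of random sampling in computational geometry, II, \emph{Discrete Comput. Geom.} 4 (1989), 387--421.

\bibitem{GW} B. G\"artner and E. Welzl, A simple sampling lemma: analysis and applications in geometric optimization, \emph{Discrete Comput. Geom.} 25 (2001), 569--590.

\bibitem{GHP} X. Goaoc, A. F. Holmsen and Z. Pat\'akov\'a, Intersection patterns in spaces with a forbidden homological minor, arXiv:2103.09286.

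\bibitem{GPPTW} X. Goaoc, P. Pat\'ak, Z. Pat\'akov\'a, M. Tancer and U. Wagner, Bounding Helly numbers via Betti numbers, in \emph{A Journey Through Discrete Mathematics}, Springer, 2017, 407--447.

\bibitem{Holmsen} A. F. Holmsen, Large cliques in hypergraphs with forbidden substructures, \emph{Combinatorica} 40 (2020), 527--537.

\bibitem{Kalai} G. Kalai, Combinatorial expectations from commutative algebra, in \emph{Combinatorial Commutative Algebra}, Oberwolfach Reports 1 (2004).

\bibitem{KP} G. Kalai and Z. Pat\'akov\'a, Intersection patterns of planar sets, \emph{Discrete Comput. Geom.} 64 (2020), 304--323.

\bibitem{Lovasz} L. Lov\'asz, Kneser's conjecture, chromatic number, and homotopy, \emph{J. Combin. Theory Ser. A} 25 (1978), 319--324.

\bibitem{Mader} W. Mader, Homomorphieeigenschaften und mittlere Kantendichte von Graphen, \emph{Math. Ann.} 174 (1967), 265--268.

\bibitem{Mat} J. Matou\v sek, Bounded VC-dimension implies a fractional Helly theorem, \emph{Discrete Comput. Geom.} 31 (2004), 251--255.

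\bibitem{MY} S. Moran and A. Yehudayoff, On weak $\varepsilon$-nets and the Radon number, \emph{Discrete Comput. Geom.} 64 (2020), 1125--1140.

\bibitem{Pat} Z. Pat\'akov\'a, Bounding Radon numbers via Betti numbers, arXiv:1908.01677.

\bibitem{Wagner} U. Wagner, Minors in random and expanding hypergraphs, \emph{Proc. SoCG 2011}, 351--360.

\end{thebibliography}

\end{document}
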